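\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}

\title[Transitive expansive homeomorphisms]{Transitive expansive homeomorphisms of manifolds without local product structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct transitive expansive homeomorphisms of closed manifolds whose periodic points are nowhere dense. They have no local product structure on any open set, are not factors of subshifts of finite type, and have several measures of maximal entropy.
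\end{abstract}

\maketitle

\section{Introduction}\label{s.intro}

On a closed surface, expansiveness forces a hyperbolic picture: Lewowicz \cite{L2} and Hiraide \cite{H} proved that an expansive homeomorphism is conjugate to an Anosov or a pseudo-Anosov map. The picture breaks down in dimension three, as shown by the quasi-Anosov diffeomorphism of Franks and Robinson \cite{FR}. That example has wandering points, and a basic problem in the classification of expansive systems is whether these are the only obstruction. We first fix the terminology.

A homeomorphism $f$ of a compact metric space $M$ is \emph{expansive}, with \emph{expansivity constant} $\alpha>0$, if any two distinct points $x,y$ satisfy $d(f^nx,f^ny)>\alpha$ for some $n\in\Z$. The local stable set of $x$ is
$$W^s_\varepsilon(x)=\{y: d(f^nx,f^ny)\le\varepsilon\text{ for all }n\ge0\},$$
and $W^u_\varepsilon(x)$ is the local stable set for $f^{-1}$. Let $M$ be an $n$-manifold. An open set $V$ has a \emph{local product structure} if there are an expansivity constant $\varepsilon$ and a homeomorphism $V\cong\R^k\times\R^{n-k}$ whose two slices through each $x\in V$ are $W^s_\varepsilon(x)\cap V$ and $W^u_\varepsilon(x)\cap V$. We call $f$ \emph{transitive} if it has a dense forward orbit. In that case the nonwandering set $\Omega(f)$ is all of $M$.

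\begin{question}\label{q.main}
Let $f$ be an expansive homeomorphism of a closed connected manifold $M$ with $\Omega(f)=M$. Are the periodic points dense? Does some open set have a local product structure?
\end{question}

There is a good deal of evidence for a positive answer. Assuming that topologically hyperbolic periodic points are dense, Vieitez \cite{V1} showed that in dimension three $f$ is conjugate to a linear Anosov map. Under the same assumption, Artigue, Brum and Potrie \cite{ABP} obtained a local product structure around every point of an open and dense set, in any dimension. For $C^{1+\theta}$ diffeomorphisms of three-manifolds, Vieitez \cite{V2} replaced the assumption by $\Omega(f)=M$. The answer is also positive for quasi-Anosov diffeomorphisms, by Ma\~n\'e \cite{M}, and for dynamically coherent partially hyperbolic diffeomorphisms with one-dimensional center, by Sambarino and Vieitez \cite{SV}. See \cite{LC} and \cite{P} for surveys of the subject and its open problems. To our knowledge, no counterexample was known in any dimension.

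We show that both parts of Question \ref{q.main} have a negative answer, even for transitive maps.

\begin{theorem}\label{t.main}
Let $n=12$ or $n\ge14$. There is a homeomorphism $G$ of a closed connected $n$-manifold $M$ such that:
\begin{enumerate}
\item $G$ is expansive and transitive.
\item All $G$-invariant probability measures are supported on one closed nowhere dense set.
\item $G$ has more than one measure of maximal entropy.
\end{enumerate}
For $n=12$ one can take $M=(\T^3\#\T^3)^4$.
\end{theorem}

Fried \cite{F} calls an expansive homeomorphism \emph{finitely presented} if it is a factor of a subshift of finite type. These are the expansive systems with Markov partitions. They include Anosov maps, pseudo-Anosov maps and their products.

\begin{corollary}\label{c.main}
The homeomorphisms of Theorem \ref{t.main} satisfy $\Omega(G)=M$, and:
\begin{enumerate}
\item Their periodic points are nowhere dense.
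\item No nonempty open set has a local product structure.
\item They are not finitely presented.
\end{enumerate}
\end{corollary}

Sambarino and Vieitez \cite{SV} read expansiveness as a topological quasi-Anosov property. They show that a center arc shrinks in the future, shrinks in the past, or grows in both directions of time. Arcs of the first two kinds produce a repeller $\cR$ and an attractor $\cA$ of different indices. In their setting these sets are disjoint, so they cannot coexist when $\Omega(f)=M$.

Similar objects appear in our construction. We first build an expansive map of $\T^3\#\T^3$ in which $\cA$ and $\cR$ touch, so that pseudo-orbits can return from $\cA$ to $\cR$. We then show that arcs of the third kind are a source of flexibility. In a product of four copies of that map, a generic arc grows in both directions of time, and points can be pushed along it \emph{without changing the expansivity constant} (Lemma \ref{l.push}). Such pushes turn pseudo-orbits into orbits, and a Baire argument concludes.

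The three-dimensional map is a degenerate version of the construction in \cite{FR}. Expansive $C^0$ modifications of the Franks--Robinson example were used by Artigue \cite{A} to produce a stable set that is not locally connected. The use of quadratic cones to certify expansiveness goes back to Lewowicz \cite{L1}, and the category method for transitivity to Oxtoby \cite{O}.

Our perturbations are small only in the $C^0$ topology, and the examples have no invariant measure of full support. We therefore leave open the following.

\begin{question}
Does Question \ref{q.main} have a positive answer for diffeomorphisms, or for volume preserving homeomorphisms? What is the least dimension of a counterexample?
\end{question}

\section{Proof of Theorem \ref{t.main} and Corollary \ref{c.main}}\label{s.proofmain}

The next proposition collects what we need about the three-dimensional building block. Its proof is postponed to Section \ref{s.proofprop}.

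A homeomorphism $f$ acts \emph{properly} on an invariant open set if every compact subset of it meets only finitely many of its own iterates. Once $\alpha$ is fixed, we write $x\sim_s z$ if $d(f^nx,f^nz)\le\alpha$ for all large $n$, and $x\sim_u z$ if the same holds for $f^{-1}$. A \emph{null} set is a set of zero Lebesgue measure.

\begin{proposition}\label{p.block}
There are a homeomorphism $f$ of a manifold $N$ homeomorphic to $\T^3\#\T^3$, an expansivity constant $\alpha$ for $f$, two fixed points $p_\pm$, and an $f$-invariant smooth structure on $N^*=N\setminus\{p_\pm\}$, with the following properties.
\begin{enumerate}
\item There are compact, invariant, nowhere dense sets $\cA,\cR$ with $\cA\cap\cR=\{p_\pm\}$. The maps $f|\cA$ and $f^{-1}|\cR$ are conjugate, topologically mixing and of positive entropy. Moreover, $f$ acts properly on $\cD=N\setminus(\cA\cup\cR)$.
\item There are $Df$-invariant families of subspaces $E^s,E^u$, closed as subsets of $TN^*$, with $E^s(x)\cap E^u(x)=\{0\}$ for every $x$. On $N\setminus\cA$ the family $E^u$ is a smooth line field. On $\cA\cap N^*$ it is the restriction of a $C^1$ plane field.
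\item If $x_i\ne z_i$ both converge to $x\in N^*$ and $z_i\in W^u_\alpha(x_i)$, then every limit direction of $z_i-x_i$ (in a chart) lies in $E^u(x)$.
\item There are finitely many $C^1$ maps $\zeta$ into $N^*$, each defined on an open subset of $N^*\times\R^j$ or of $\{p_\pm\}\times\R^j$ with $j\in\{1,2\}$, such that whenever $x\in N$, $z\in N^*$ and $x\sim_uz$, we have $z=\zeta(x,v)$ for some $\zeta$ and $v$. One can take $j=1$ if $z\in\cD$, and also if $x$ is outside a fixed null set.
\item The points $z\in\cD$ such that $z\sim_uf^{-m}z$ for some $m\ge1$ lie on countably many smooth curves.
\end{enumerate}
Items (2)--(5) also hold with $(f,\cA,u)$ replaced by $(f^{-1},\cR,s)$.
\end{proposition}

Let $M=N^4$ with the maximum distance and $F=f\times f\times f\times f$. Then $\alpha$ is an expansivity constant for $F$. We consider the invariant sets
$$\Omega_0=(\cA\cup\cR)^4,\qquad \cO=\{x\in(N^*)^4:\text{ at least three coordinates of $x$ are in }\cD\}.$$
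The first is compact and nowhere dense, and contains the limit sets of all $F$-orbits. The second is an open and dense subset of $M$, disjoint from $\Omega_0$, and is a smooth manifold. On $\cO$ let $E^s_F,E^u_F$ be the direct sums of the spaces given by the four factors. Their dimensions are $4$ or $5$.

\begin{lemma}\label{l.O}
The map $F$ acts properly on $\cO$ and is chain transitive on $\Omega_0$. If $B\subset M$ is open and connected, so is $B\cap\cO$.
\end{lemma}

\begin{proof}
For any two points of $\cO$ there is an index at which both have their coordinate in $\cD$. So properness follows from that of $f|\cD$.

The sets $\cA$ and $\cR$ are transitive and share a fixed point. Hence any two points of $\cA\cup\cR$ are joined by $\delta$-chains of every sufficiently large length, and this passes to the product.

Finally, let $U$ be a product of four connected open sets. Two points of $U\cap\cD^4$ can be joined in $U\cap\cO$ by moving one coordinate at a time and avoiding $p_\pm$. As $\cD^4$ is dense, $U\cap\cO$ is connected and dense in $U$. The last claim follows.
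\end{proof}

\begin{definition}
A homeomorphism $G$ of $M$ is \emph{tame} if $G=\varphi\circ F$, where $\varphi$ is a compactly supported smooth diffeomorphism of $\cO$ extended by the identity, and $G$ acts properly on $\cO$.
\end{definition}

Let $G$ be tame. Each $G$-orbit is eventually an $F$-orbit in both directions of time, so the sequences in
$$H^+=\lim_{n\to+\infty}F^{-n}G^n,\qquad H^-=\lim_{n\to+\infty}F^{n}G^{-n}$$
are eventually constant at each point. Outside $\cO$ both maps are the identity. On $\cO$ the sequences stabilize locally uniformly, and so do their inverses. Hence $H^\pm|\cO$ are diffeomorphisms of $\cO$ conjugating $G$ to $F$. Observe that $x\sim_sz$ for $G$ if and only if $H^+x\sim_sH^+z$ for $F$, and similarly for $\sim_u$ and $H^-$.

Let $E^s_G$ be the pull-back of $E^s_F$ by $H^+$, and $E^u_G$ the pull-back of $E^u_F$ by $H^-$. These families are $DG$-invariant and closed in $T\cO$.

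\begin{lemma}\label{l.secant}
Let $G$ be tame and let $x_i\ne z_i$ converge to $x\in\cO$. If $d(G^{-n}x_i,G^{-n}z_i)\le\alpha$ for all $n\ge1$, then every limit direction of $z_i-x_i$ lies in $E^u_G(x)$. The same holds for forward iterates and $E^s_G(x)$.
\end{lemma}

\begin{proof}
Choose a neighborhood $V$ of $x$ and $m\ge1$ such that the backward $G$-orbit of each point of $G^{-m}(V)$ is an $F$-orbit. Apply Proposition \ref{p.block}(3) to each coordinate of $G^{-m}x_i$ and $G^{-m}z_i$, and return by the diffeomorphism $G^m$ of $\cO$.
\end{proof}

\begin{definition}
A tame homeomorphism $G$ is \emph{admissible} if $\alpha$ is an expansivity constant for $G$ and $E^s_G(x)\cap E^u_G(x)=\{0\}$ for every $x\in\cO$.
\end{definition}

Thus $F$ is admissible. We now find the arcs along which admissible maps can be perturbed. By item (b) below, no subarc stays of diameter at most $\alpha$ in the future or in the past.

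\begin{lemma}\label{l.arc}
Let $G$ be tame, let $B\subset M$ be open and connected, and let $B_0,B_1\subset B$ be nonempty open sets. There is a smooth embedding $\gamma:[-1,2]\to B\cap\cO$ with $\gamma(0)\in B_0$ and $\gamma(1)\in B_1$ such that, for all $t,t'$:
\begin{enumerate}
\item[(a)] $\dot\gamma(t)\notin E^s_G(\gamma(t))+E^u_G(\gamma(t))$.
\item[(b)] If some $x\in M$ satisfies $x\sim_u\gamma(t)$ and $x\sim_s\gamma(t')$, then $t=t'$.
\item[(c)] There is no $m\ge1$ with $\gamma(t)\sim_uG^{-m}(\gamma(t'))$.
\end{enumerate}
Here the relations are those of $G$.
\end{lemma}

\begin{proof}
By Lemma \ref{l.O} there is a smooth embedding $\gamma_0:[-1,2]\to B\cap\cO$ with $\gamma_0(0)\in B_0$ and $\gamma_0(1)\in B_1$. Identify a neighborhood of its image with an open subset of $\R^{12}$ and put
$$\gamma(t)=\gamma_0(t)+a+tb,\qquad (a,b)\in\R^{24}\text{ small}.$$
We show that each condition fails only on a null set of parameters $(a,b)$. We use that a $C^1$ image in $\R^{24}$ of a manifold of lower dimension, or of a null subset of a $24$-manifold, is null.

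\smallskip
\noindent\emph{Condition (a).} By Proposition \ref{p.block}(2), the set $E^s_G+E^u_G\subset T\cO$ is covered by finitely many $C^1$ images of manifolds of dimension at most $12+5+5=22$. The pair $(a,b)$ is a smooth function of $(t,\gamma(t),\dot\gamma(t))$, and $1+22<24$.

\smallskip
\noindent\emph{Condition (b).} Let $x\in M$ and $z\in\cO$ with $x\sim_uz$. Apply Proposition \ref{p.block}(4) to the coordinates of $H^-x$ and $H^-z$. Three coordinates of $H^-z$ are in $\cD$. Therefore $z$ is given by one of finitely many $C^1$ functions of $x$ and of at most five real parameters, and four parameters suffice unless $x$ is in a null set. Here we use one list of functions for $x\in\cO$, where $H^-$ is smooth, and another for $x\notin\cO$, where $H^-x=x$. Points $x$ with a coordinate equal to $p_\pm$ range over manifolds of dimension at most $9$.

The same applies to $z'\in\cO$ with $x\sim_sz'$. So the pairs $(z,z')$ which arise from some $x$ are covered by finitely many $C^1$ images of manifolds of dimension at most $21$ and of null subsets of manifolds of dimension $22$. For $t\ne t'$, the pair $(a,b)$ is a smooth function of $(t,t',\gamma(t),\gamma(t'))$. Hence (b) fails only on a null set.

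\smallskip
\noindent\emph{Condition (c).} Taking $x=G^{-m}z'$ above, the pairs $(z,z')$ with $z\sim_uG^{-m}z'$ depend on at most $17$ parameters. This settles the case $t\ne t'$. By Proposition \ref{p.block}(5), the points $z\in\cO$ with $z\sim_uG^{-m}z$ lie on countably many manifolds of dimension $3+3=6$. Since $a$ is a smooth function of $(t,\gamma(t),b)$ and $1+6+12<24$, the case $t=t'$ follows too.
\end{proof}

In $\R^5\times\R^6$ consider the disjoint open cones
$$C^s=\{(w_1,w_2):|w_1|>|w_2|\},\qquad C^u=\{(w_1,w_2):|w_1|<|w_2|\}.$$

\begin{lemma}\label{l.tube}
Let $G$ be admissible and let $\gamma$ be as in Lemma \ref{l.arc}. There are smooth coordinates $(t,w)\in\R\times(\R^5\times\R^6)$ near $\gamma$, with $\gamma(t)=(t,0)$, such that at every point of $\gamma$
\begin{equation}\label{e.cones}
dw(E^s_G\setminus\{0\})\subset C^s,\qquad dw(E^u_G\setminus\{0\})\subset C^u.
\end{equation}
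\end{lemma}

\begin{proof}
Trivialize the normal bundle $T_{\gamma(t)}M/\R\dot\gamma(t)\cong\R^{11}$. By (a) and admissibility, $E^s_G$ and $E^u_G$ project injectively onto independent subspaces $P^s_t,P^u_t\subset\R^{11}$ of dimension at most $5$. Call an isomorphism $\Theta:\R^{11}\to\R^5\times\R^6$ \emph{adapted at $t$} if it maps $P^s_t\setminus\{0\}$ into $C^s$ and $P^u_t\setminus\{0\}$ into $C^u$. Such isomorphisms exist for every $t$. The condition is open in $(t,\Theta)$, because the two families are closed.

We claim that two isomorphisms adapted at $t$ can be joined by a path of adapted ones, after composing one of them with an element of $O(5)\times O(6)$. Shrink to zero the $w_2$ component of $\Theta|P^s_t$ and the $w_1$ component of $\Theta|P^u_t$. The images stay in their cones, so this is a path of injective maps of $P^s_t\oplus P^u_t$, and it extends to a path of isomorphisms. Deform further, by the Gram--Schmidt process, until $P^s_t\to\R^5$ and $P^u_t\to\R^6$ are isometric. An element of $O(5)\times O(6)$ now makes the two isomorphisms agree on $P^s_t\oplus P^u_t$. As $\dim P^u_t<6$, it can be chosen so that they also have the same orientation. They are then joined by a path that is constant on $P^s_t\oplus P^u_t$, which proves the claim.

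Divide $[-1,2]$ into finitely many closed intervals, on each of which some constant isomorphism is adapted. Going from left to right, use the claim at each division point, correcting the next isomorphism by $O(5)\times O(6)$. The connecting path is compact, so it remains adapted for nearby $t$, and we traverse it in a short interval. After smoothing we get a smooth family $\Theta_t$ adapted at each $t$. Take tubular coordinates with $dw=\Theta_t$ along $\gamma$.
\end{proof}

The following lemma is the main step. The perturbation moves points only in the direction of the arc, so it does not affect the coordinate $w$ that distinguishes stable from unstable.

\begin{lemma}\label{l.push}
Let $G$ be admissible, let $B\subset M$ be open and connected, and let $B_0,B_1\subset B$ be nonempty open sets. There is a homeomorphism $\psi$ supported in $B$ such that $\psi(B_0)\cap B_1\ne\emptyset$ and $\psi\circ G$ is admissible.
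\end{lemma}

\begin{proof}
Take $\gamma$ and $(t,w)$ from the two previous lemmas. By (c), the arc is disjoint from its nontrivial $G$-iterates. By properness, the same holds for some neighborhood $V$ of it. For small $\eta>0$ the tube
$$K_\eta=\{-\tfrac12\le t\le\tfrac32,\ |w|\le\eta\}$$
lies in $V\cap B\cap\cO$, and \eqref{e.cones} holds on it. Let $\psi_\eta$ be a smooth diffeomorphism supported in $K_\eta$ with $w\circ\psi_\eta=w$ and $\psi_\eta(\gamma(0))=\gamma(1)$, obtained by flowing along a multiple of $\partial_t$. We show that $G_\eta=\psi_\eta\circ G$ is admissible for small $\eta$.

A $G_\eta$-orbit visits $K_\eta$ at most once. Before and after the visit it follows $G$-orbits. Since $G$ acts properly on $\cO$, so does $G_\eta$, and $G_\eta$ is tame.

Along an orbit that misses $K_\eta$ the spaces $E^s,E^u$ are unchanged. For $x\in K_\eta$ we have
$$E^s_{G_\eta}(\psi_\eta x)=E^s_G(\psi_\eta x),\qquad E^u_{G_\eta}(\psi_\eta x)=D\psi_\eta(E^u_G(x)).$$
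These intersect trivially by \eqref{e.cones}, since $dw\circ D\psi_\eta=dw$.

It remains to check the expansivity constant. Suppose that, for a sequence $\eta_i\to0$, there are two distinct $G_{\eta_i}$-orbits $(x^i_n)$ and $(\tilde x^i_n)$ at distance at most $\alpha$ for all $n\in\Z$. One of them must visit $K_{\eta_i}$, because $\alpha$ is an expansivity constant for $G$. After exchanging them and shifting time, the first visits the tube at time $0$ and the second at a time $m_i\in[0,\infty]$, where $m_i=\infty$ means never. Put
$$a_i=G(x^i_{-1}),\qquad b_i=x^i_0=\psi_{\eta_i}(a_i),$$
and define $\tilde a_i,\tilde b_i$ in the same way. Then $a_i\ne\tilde a_i$ and $b_i\ne\tilde b_i$. Passing to a subsequence, we may assume that
$$a_i\to\gamma(t),\quad b_i\to\gamma(t'),\quad\tilde a_i\to\tilde a,\quad\tilde b_i\to\tilde b,$$
and that $m_i$ is a finite constant or tends to $\infty$. The negative $G$-iterates of $a_i$ and $\tilde a_i$ are at distance at most $\alpha$, so the same holds for $\gamma(t)$ and $\tilde a$.

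\smallskip
\noindent\textit{Claim: $\tilde a=\gamma(t)$, $\tilde b=\gamma(t')$, and $m_i\in\{0,\infty\}$ for large $i$.}

If $m_i=m$ with $0<m<\infty$, then $G^m(\tilde a)$ lies on $\gamma$ while $\tilde a\sim_u\gamma(t)$. This contradicts (c).

If $m_i=0$, then $\tilde a$ and $\tilde b$ lie on $\gamma$, with $\tilde a\sim_u\gamma(t)$ and $\tilde b\sim_s\gamma(t')$. Applying (b) with $x=\tilde a$ and with $x=\tilde b$ gives the claim.

If $m_i\to\infty$, then $\tilde a=\tilde b$, and the nonnegative $G$-iterates of this point are within $\alpha$ of those of $\gamma(t')$. By (b) we have $t=t'$. Expansiveness of $G$ then gives $\tilde a=\gamma(t)$. For large $i$ the point $\tilde b_i$ is therefore in $V$, so its positive iterates miss the tube and $m_i=\infty$. The claim is proved.

\smallskip
By the claim, the forward $G$-orbits of $b_i$ and $\tilde b_i$ stay within $\alpha$ of each other for large $i$. Lemma \ref{l.secant} applies to $a_i,\tilde a_i$ at $\gamma(t)$ and to $b_i,\tilde b_i$ at $\gamma(t')$. Together with \eqref{e.cones} it gives, for large $i$,
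$$w(a_i)-w(\tilde a_i)\in C^u,\qquad w(b_i)-w(\tilde b_i)\in C^s.$$
The two vectors are equal because $\psi_{\eta_i}$ preserves $w$, a contradiction.
\end{proof}

We give $\mathrm{Homeo}(M)$ the topology of uniform convergence, which is completely metrizable.

\begin{lemma}\label{l.connect}
Let $G$ be admissible and let $U,U'$ be nonempty open sets. Arbitrarily close to $G$ there is an admissible $\widehat G$ with $\widehat G^m(U)\cap U'\ne\emptyset$ for some $m\ge1$.
\end{lemma}

\begin{proof}
Both limit sets of any $G$-orbit lie in $\Omega_0$, where $G=F$. By Lemma \ref{l.O}, $G$ is chain transitive on $M$. Given $\varepsilon>0$, take a chain $x_0\in U,x_1,\dots,x_m\in U'$ with very small jumps. After moving it slightly, the $2m$ points $G(x_{i-1}),x_i$, for $1\le i\le m$, are distinct. Since $\dim M\ge3$, we can join these pairs by small disjoint arcs. Thickening the arcs gives pairwise disjoint connected open sets $B^i\ni G(x_{i-1}),x_i$ of diameter less than $\varepsilon$.

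Set $U_0=U\cap G^{-1}(B^1)$, $Q_i=B^i\cap G^{-1}(B^{i+1})$ for $1\le i<m$, and $Q_m=B^m\cap U'$. These open sets are nonempty. For $i=1,\dots,m$, apply Lemma \ref{l.push} to the admissible map $\psi_{i-1}\cdots\psi_1G$ and the subsets $G(U_{i-1})$ and $Q_i$ of $B^i$. It gives $\psi_i$, supported in $B^i$, such that $\psi_i\cdots\psi_1G$ is admissible and $U_i=\psi_iG(U_{i-1})\cap Q_i$ is nonempty.

The supports are disjoint. Hence $\widehat G=\psi_m\cdots\psi_1G$ is $\varepsilon$-close to $G$ and equals $\psi_iG$ on $U_{i-1}$. It follows that $U_m\subset\widehat G^m(U)\cap U'$.
\end{proof}

\noindent\textbf{Proof of Theorem \ref{t.main}:} Let $\mathcal X$ be the closure in $\mathrm{Homeo}(M)$ of the set of admissible maps. It is a nonempty Baire space, and all its elements agree with $F$ on $\Omega_0$. Each of the following three properties is residual in $\mathcal X$.

\smallskip
\noindent\textbullet\ \emph{Expansiveness.} By compactness, $\alpha$ is an expansivity constant for $G$ if and only if for every $j\ge1$ there is $k$ such that
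$$d(x,y)\ge 1/j\ \Longrightarrow\ \max_{|l|\le k}d(G^lx,G^ly)>\alpha.$$
For each $j$ this is an open condition on $G$, and every admissible map satisfies it.

\smallskip
\noindent\textbullet\ \emph{Transitivity.} For $U,U'$ in a countable basis, the condition that $G^m(U)$ meets $U'$ for some $m\ge1$ is open. It is dense in $\mathcal X$ by Lemma \ref{l.connect}.

\smallskip
\noindent\textbullet\ \emph{All invariant measures are supported on $\Omega_0$.} Let $\chi(G)$ be the maximum of $\int d(x,\Omega_0)\,d\mu(x)$ over the $G$-invariant probability measures. If $G_i\to G$, every weak limit of $G_i$-invariant measures is $G$-invariant, so $\chi$ is upper semicontinuous. It vanishes on admissible maps, whose recurrent points all lie in $\Omega_0$. Thus each set $\{\chi<1/j\}$ is open and dense in $\mathcal X$.

\smallskip
Take $G\in\mathcal X$ with the three properties. Let $e>0$ be the entropy of $f|\cA$. The set $\Omega_0$ is a union of sixteen compact invariant sets, each of entropy $4e$. By the variational principle $G$ has entropy $4e$. Being expansive, $G|\cA^4$ and $G|\cR^4$ each have an invariant measure of that entropy. The two measures differ, because $\cA^4\cap\cR^4$ is finite. This proves the theorem for $n=12$.

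For $n\ge14$, take the product of $G$ with a hyperbolic automorphism of $\T^{n-12}$. The product is transitive because the automorphism is topologically mixing. The other properties pass to the product directly. \qed

\medskip
\noindent\textbf{Proof of Corollary \ref{c.main}:} Periodic orbits carry invariant measures, which gives (1).

For (2), suppose that $V\ne\emptyset$ has a local product structure with constant $\varepsilon$. Take $x\in V$ with dense forward orbit and a small box $D^s\times D^u\subset V$, where $D^s,D^u$ are closed balls centered at $x$ in its two slices. By expansiveness and compactness, the diameters of $G^m(W^s_\varepsilon(y))$ and $G^{-m}(W^u_\varepsilon(y))$ tend to zero uniformly in $y$. Choose $m$ large with $G^mx$ very close to $x$. Then $G^m(D^s)$ lies in the box. Projecting it to $D^s$ and applying Brouwer's theorem, we find $z\in D^s$ such that $G^mz$ is on the unstable slice of $z$. The ball $D=\{z\}\times D^u$ lies in $W^u_\varepsilon(G^mz)$. So $G^{-m}(D)$ lies in $W^u_\varepsilon(z)$ and is very close to $z$, whence $G^{-m}(D)\subset D$. By Brouwer's theorem again, the box contains a periodic point. Periodic points are thus dense in $V$, contrary to (1).

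For (3), suppose that $G$ is a factor of a subshift of finite type, and lift a point with dense forward orbit. The $\omega$-limit set of the lift maps onto $M$, and it lies in the closure of the periodic points of the subshift. This also contradicts (1). \qed

\section{Proof of Proposition \ref{p.block}}\label{s.proofprop}

As in \cite{FR}, we glue a derived-from-Anosov map of $\T^3$ to its inverse. Our gluing makes the stable and unstable lines coincide along two invariant arcs, which we then collapse.

Let $L\in SL(3,\Z)$ have the irreducible characteristic polynomial $X^3+X-1$. Its eigenvalues are $\sigma\in(0,1)$ and $\lambda,\bar\lambda$, with $\rho=|\lambda|>1$. Choose linear coordinates $(y,\tau)\in\C\times\R$ such that $L(y,\tau)=(\lambda y,\sigma\tau)$ and $\{|y|\le1,|\tau|\le1\}$ embeds in $\T^3$. We call the $\tau$ direction \emph{vertical} and the $y$ directions \emph{horizontal}. By irreducibility, vertical lines are dense in $\T^3$ and $y\mapsto(y,0)\in\T^3$ is injective.

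Let $\beta:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,\frac13]$, strictly decreasing on $[\frac13,\frac23]$, and zero afterwards. Let $\Psi$ be the time-$c$ map of the vector field $\beta(|y|)\beta(|\tau|)\tau\partial_\tau$, where $\sigma e^c=\rho$, and put $g=L\circ\Psi$. This is Smale's construction \cite{S}. In the chart, $g(y,\tau)=(\lambda y,g_y(\tau))$, with $g_y=g_0$ for $|y|\le\frac13$. Everywhere on $\T^3$,
$$Dg(dy,d\tau)=(\lambda\,dy,\ a\,d\tau+b(dy)),$$
where $a$ is a positive function and $b$ takes values in the real linear forms on $\C$.

Near $0$ the map $g$ is $(\lambda y,\rho\tau)$. Let $\mathcal B$ be the basin of repulsion of this source and $\Lambda=\T^3\setminus\mathcal B$. Extending the local coordinates by the dynamics gives global coordinates $(y,t)\in\C\times\R$ on $\mathcal B$ in which $g(y,t)=(\lambda y,\rho t)$. The sets $\ell_y=\{y\}\times\R$ are open vertical segments of $\T^3$. Let $\tau_*$ be the smallest positive fixed point of $g_0$ and $q_\pm=(0,\pm\tau_*)\in\Lambda$. For $|y|\le\frac13$ the two systems of coordinates are related by
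\begin{equation}\label{e.T}
\tau=T(t),\qquad T:\R\to(-\tau_*,\tau_*),\qquad T(\rho t)=g_0(T(t)).
\end{equation}
In particular, the backward orbits of the two endpoints of any $\ell_y$ converge to $q_+$ and $q_-$ respectively.

The next two lemmas are classical. We check them for this model.

\begin{lemma}\label{l.DA}
The set $\Lambda$ is a null, topologically mixing hyperbolic attractor, and $a<1$ on $\Lambda$. There is a map $h(x)=x+(0,u(x))$, with $u:\T^3\to\R$ continuous, such that $hg=Lh$. It maps $\overline{\ell_y}$ to $(y,0)$, and the segments $\overline{\ell_y}$ are exactly its nontrivial fibers.
\end{lemma}

\begin{proof}
Where $\beta(|y|)\beta(|\tau|)=0$ we have $a=\sigma$. Elsewhere put $r(y,\tau)=g_y(\tau)/\tau$, extended continuously to $\tau=0$. The formula for the derivative of a one-dimensional flow gives
$$a=r\,\frac{\beta(|g_y(\tau)|/\sigma)}{\beta(|\tau|)}\le r.$$
So $r$ is nonincreasing in $|\tau|$, and it is clearly nonincreasing in $|y|$. If $a(y,\tau)\ge1$, then $r(y/\lambda,\tau)>1$. This is immediate if $r(y,\tau)>1$. If $a=r=1$, the flow segment lies where $\beta(|\tau|)=1$, so $0<\beta(|y|)<1$ and decreasing $|y|$ strictly increases $r$. By monotonicity of $r$, the backward orbit of $(y,\tau)$ then tends to $0$. Hence $a<1$ on $\Lambda$, and $\Lambda$ is hyperbolic with vertical stable direction. It attracts $\T^3\setminus\{0\}$. It contains no vertical segment, since the backward iterates of one would become long and meet $\mathcal B$.

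The maps $L^ng^{-n}$ displace points vertically and converge uniformly to $h$, because $\sigma<1$. So $h$ is monotone on vertical lines, and its fibers are points or compact vertical segments. Considering backward orbits near $0$, we get $h(\ell_y)=(y,0)$, and these values are distinct. Since $\Lambda$ contains no vertical segment, the nontrivial fibers are the $\overline{\ell_y}$.

These segments are pairwise disjoint, so $\Lambda$ meets each vertical line in a perfect set. One-point fibers are therefore dense in $\Lambda$. It follows that each nonempty open subset of $\Lambda$ contains $\Lambda\cap h^{-1}(V)$ for some nonempty open $V$. As $h(\Lambda)=\T^3$ and $L$ is mixing, $g|\Lambda$ is mixing. Finally, $\Lambda$ is a basic set of the smooth map $g^{-1}$ which is not an attractor for it, so it is null by \cite[Theorem 4.11]{B}.
\end{proof}

\begin{lemma}\label{l.plane}
There is a $C^1$ form $\vartheta=d\tau-S(dy)$ on $\T^3$ with $g^*\vartheta=a\vartheta$, and $S=0$ on $\{|y|\le\frac13,|\tau|\le\tau_*\}$. On $\Lambda$ its kernel is the unstable bundle.
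\end{lemma}

\begin{proof}
Put $A_0=1$ and $A_n(x)=a(g^{-1}x)\cdots a(g^{-n}x)$, and set
$$S_x(v)=\sum_{n\ge1}A_{n-1}(x)\,b_{g^{-n}x}(\lambda^{-n}v).$$
The $n$th term and its derivative vanish unless $g^{-n}x$ is outside a fixed neighborhood of $0$. In that case $a(g^{-i}x)<1$ for all but a bounded number of $i\in[1,n]$, so $A_j(x)\le CA_i(x)$ for $0\le i\le j\le n$. The triangular form of $Dg$ then gives $\|Dg^{-i}(x)\|\le C'/A_i(x)$ for $i\le n$. So the $n$th term has $C^1$ norm $O(n\rho^{-n})$, and $S$ is $C^1$.

By construction $S_{gx}(\lambda v)=a(x)S_x(v)+b_x(v)$, which is the identity $g^*\vartheta=a\vartheta$. The given region is backward invariant and $b$ vanishes on it, so $S$ does too. On $\Lambda$, the kernel of $\vartheta$ is a continuous invariant complement of the stable bundle, hence it is the unstable bundle.
\end{proof}

We now define $N$ and $f$. For $x=(y,t)\in\mathcal B\setminus\{0\}$ put $|x|^2=|y|^2+t^2$ and $\theta=t/|x|\in[-1,1]$, and let
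$$\Phi(y,t)=(y',t')=\frac{(e^{i\theta}\bar y,\ t)}{|x|^2}.$$
This is a smooth involution with $|\Phi(x)|=1/|x|$ and $\Phi g=g^{-1}\Phi$. Glue two copies of $\T^3\setminus\{0\}$ along $\mathcal B\setminus\{0\}$ by $\Phi$. The result is $\T^3\#\T^3$. It carries the diffeomorphism equal to $g$ on the first copy and to $g^{-1}$ on the second.

The closures of the half-axes $\{y=0,\ \pm t>0\}$ are two disjoint, smooth, invariant arcs, each joining $q_\pm$ to its twin in the second copy. Collapse them to two points $p_\pm$. Collapsing a smooth arc does not change the topological type, so the quotient $N$ is homeomorphic to $\T^3\#\T^3$. It inherits a homeomorphism $f$, and $N^*$ inherits a smooth structure.

Let $\cA$ and $\cR$ be the images of the first and second copies of $\Lambda$. The quotient map is injective on each copy. The set $\cD=\{y\ne0\}\subset\mathcal B$ has coordinates $(y,\theta)\in\C^*\times(-1,1)$, in which $f(y,\theta)=(\lambda y,\theta)$. Together with Lemma \ref{l.DA}, this gives item (1). Exchanging the two copies conjugates $f$ to $f^{-1}$, so it is enough to treat the unstable statements. On $\cD$ we have
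\begin{equation}\label{e.kappa}
y\,y'=\kappa(\theta),\qquad\text{where }\kappa(\theta)=e^{i\theta}(1-\theta^2).
\end{equation}
Note that $\kappa$ is an injective immersion of $(-1,1)$ in $\C^*$.

Define $\pi:N\to\T^3$ as $h$ on the first copy and $0$ on $\cR$. It is well defined and continuous, since $h(\overline{\ell_0})=0$ and points approaching $\cR$ approach $\overline{\ell_0}$ in the first copy. Define $\pi'$ symmetrically. Then
$$\pi f=L\pi,\qquad\pi'f=L^{-1}\pi',\qquad\pi^{-1}(0)=\cR,\qquad\pi'^{-1}(0)=\cA.$$
On $\cD$ we have $\pi=(y,0)$ and $\pi'=(y',0)$.

Fix a distance on $N$ and a number $0<\alpha<d(p_+,p_-)$ so small that the following facts and their stable counterparts hold.
\begin{itemize}
\item If $z\in W^u_\alpha(x)$, then $\pi(z)-\pi(x)$ is a short horizontal vector and $\pi'(z)-\pi'(x)$ is a short vertical vector.
\item If $x,z\in\cA$ and $z\in W^u_{2\alpha}(x)$, then $z$ is in the local unstable manifold of $x$ in the hyperbolic set $\Lambda$.
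\end{itemize}

\begin{lemma}\label{l.exp}
The number $\alpha$ is an expansivity constant for $f$.
\end{lemma}

\begin{proof}
Suppose that the orbits of $x\ne z$ stay within $\alpha$. Then $\pi(x)=\pi(z)$ and $\pi'(x)=\pi'(z)$. If both values are $0$, then $\{x,z\}=\{p_+,p_-\}$, which is excluded. By symmetry assume $\pi(x)\ne0$. Then $x,z\in\overline{\ell_y}$ in the first copy, for some $y\ne0$. On this segment $\pi'=(\kappa(\theta)/y,0)$, with $\theta=\pm1$ at the endpoints. So $x$ and $z$ are the two endpoints. Their backward orbits converge to $p_+$ and $p_-$, a contradiction.
\end{proof}

Let $E^u$ be the vertical direction of the second copy on $N\setminus\cA$, and $\ker\vartheta$ on $\cA^*=\cA\cap N^*$. Define $E^s$ symmetrically. On $\cD$ we have $E^s=\ker dy$ and $E^u=\ker dy'$, and these lines are distinct by \eqref{e.kappa}. On the rest of $N^*$ they form the hyperbolic splitting. Only the closedness of $E^u$ is missing from item (2). It requires an estimate, because $E^s$ and $E^u$ become tangent along the collapsed arcs.

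\begin{lemma}\label{l.closed}
The family $E^u$ is closed in $TN^*$ and satisfies item (3).
\end{lemma}

\begin{proof}
At $x\in N\setminus\cA$ closedness is clear. Item (3) also holds there. Indeed, $\pi'(z_i)-\pi'(x_i)$ is a vertical vector tending to zero, so $z_i-x_i$ is vertical in the second copy, by the form of $h$. From now on let $x\in\cA^*$, and work in the first copy.

For $z\in\cD$ and $v$ spanning $E^u(z)$, put $\delta(z)=|\vartheta(v)|/|dy(v)|$. By Lemma \ref{l.plane} we have $\delta\circ f=(a/\rho)\delta$. Along a curve $y'=\text{const}$ we have $y=\kappa(\theta)/y'$ and $t=\theta\sqrt{1-\theta^2}/|y'|$, so
\begin{equation}\label{e.log}
\frac{dy}{y}=\Big(i-\frac{2\theta}{1-\theta^2}\Big)d\theta,\qquad\frac{dt}{t}=\Big(\frac1\theta-\frac{\theta}{1-\theta^2}\Big)d\theta.
\end{equation}
Consider $\Delta=\{z\in\cD:\frac1{3\rho}\le|y|\le\frac13\}$, whose iterates cover $\cD$. There $\vartheta=T'(t)\,dt$, so \eqref{e.log} gives $\delta\le|tT'(t)|/|y|$ when $|\theta|$ is close to $1$. By \eqref{e.T}, replacing $t$ by $\rho t$ multiplies $tT'(t)$ by $g_0'(T(t))$, and $g_0'(\pm\tau_*)<1$. Hence $tT'(t)\to0$ as $|t|\to\infty$. So on $\Delta$ the function $\delta$ is bounded and tends to $0$ as $|\theta|\to1$.

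The closure of $\Delta$ in $\T^3$ misses $0$, and is therefore uniformly attracted to $\Lambda$. Thus $\delta\le C\rho^{-n}$ on $f^n(\Delta)$ for $n\ge0$. In particular $\delta$ is bounded wherever $|y|$ is bounded away from zero.

Let $x_i\in\cD$ converge to $x$. Since $\pi(x)\ne0$, the numbers $|y(x_i)|$ are bounded away from zero. Along a subsequence, either they tend to infinity, or the $x_i$ lie in a fixed $f^n(\Delta)$ and $|\theta(x_i)|\to1$. In both cases $\delta(x_i)\to0$. Since $\vartheta$ is continuous, $E^u$ is closed.

Now let $x_i,z_i\to x$ be as in item (3). Extend $y'$ by zero on $\cA$. Then $y'(x_i)$ and $y'(z_i)$ tend to zero, and they are equal for large $i$ because $\pi'(z_i)-\pi'(x_i)$ is short and vertical. If the common value is zero, both points are in one local unstable manifold of $\Lambda$ and we are done.

Otherwise both points lie on one curve $y'=\text{const}$ in $\cD$. Let $J_i$ be the subarc joining them and $\epsilon_i=|y(z_i)-y(x_i)|$. Since $\pi(z_i)-\pi(x_i)$ is a horizontal vector tending to zero and $y\mapsto(y,0)$ is injective, we have $\epsilon_i\to0$. Hence $y(z_i)/y(x_i)\to1$, and \eqref{e.kappa} gives $\theta(z_i)-\theta(x_i)\to0$. By \eqref{e.log}, the direction of $d\log y/d\theta$ is a uniformly continuous function of $\theta\in(-1,1)$. So $\log y(J_i)$ is asymptotically straight and its length tends to zero. It follows that $y(J_i)$ has length $(1+o(1))\epsilon_i$.

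As $\delta$ and $S$ are bounded on the $J_i$, these arcs have length $O(\epsilon_i)$ and converge to $x$. Then $\delta\to0$ uniformly on $J_i$, by the previous step. Integrating along $J_i$ gives $\vartheta_x(z_i-x_i)=o(\epsilon_i)$. So every limit direction lies in $\ker\vartheta_x=E^u(x)$.
\end{proof}

It remains to prove items (4) and (5). Let $\ell$ be the vertical line through the source in the second torus. If $x\sim_uz$, then $\pi'(x)$ and $\pi'(z)$ are on the same stable line of $L$. Since $h$ preserves each vertical line, $x$ and $z$ are on the same vertical line of the second torus, where the points of $\cA$ are all regarded as the source. For $z\in N^*$ there are three cases.

\smallskip
\noindent\textbullet\ If $z\notin\cA$, then $z$ is a vertical translate of $x$ or of the source. This gives maps $\zeta$ with $j=1$.

\smallskip
\noindent\textbullet\ If $z\in\cA$ and $x\in\cA$, then $z$ is in the unstable manifold of $x$ in $\Lambda$. This manifold lifts to a graph over $\C$ tangent to $\ker\vartheta$. So $z$ is the image of $x$ under the time-one map of the $C^1$ vector field $(v,S(v))$, for some $v\in\C$. This gives maps $\zeta$ with $j=2$.

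\smallskip
\noindent\textbullet\ If $z\in\cA$ and $x\notin\cA$, then $x\in\ell$. The forward $g$-orbit of $x$ in the second torus accumulates only on $\Lambda\cap h^{-1}(0)=\{q_\pm\}$, so $f^{-n}x$ converges to $p_+$ or to $p_-$. By the choice of $\alpha$, the point $z$ is in the unstable manifold of $q_+$ or $q_-$ in $\Lambda$. This gives maps $\zeta$ with $j=2$ that do not depend on $x$.

\smallskip
In the last two cases $z\notin\cD$, and $x$ belongs to the null set $\cA\cup\ell$. This proves (4).

Finally, if $z\in\cD$ and $z\sim_uf^{-m}z$, then the vertical line of $z$ in the second torus is invariant under $g^m$, hence under $L^m$. It therefore contains a fixed point of $L^m$. There are only countably many such lines, which proves (5) and completes the proof of Proposition \ref{p.block}. \qed

\end{document}
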